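\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=30mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks

\begin{document}

\title[The exact Yamada--Watanabe condition]{The Exact Yamada--Watanabe Condition for Stochastic Reaction-Diffusion Systems with Rough Noise}
\author{Claude}
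\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider stochastic reaction-diffusion systems driven by noise whose spatial covariance has a singularity of order $\alpha\in[0,2)$. One-dimensional space-time white noise corresponds to $\alpha=1$. We prove pathwise uniqueness whenever the squared modulus of continuity $\rho$ of the noise coefficient satisfies $\int_{0+}(s^\alpha/\rho(s))^{2/(2-\alpha)}\,ds=\infty$. For every $\rho$ violating this condition, we show that uniqueness fails already for the heat equation. We also obtain positivity and strong existence of solutions.
\end{abstract}

\maketitle

\section{Introduction}

Reaction-diffusion systems with multiplicative noise model populations and chemical species that are subject to random fluctuations. We study systems of the form
\begin{equation}\label{eq.rds}
du_l=\big[A_lu_l+f_l(x,u_1,\dots,u_r)\big]\,dt+\sum_{j=1}^\infty g_{l,j}(x,u_l)\,dW_{l,j},\qquad l=1,\dots,r,
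\end{equation}
on a bounded Lipschitz domain $\OO\subset\R^d$ or on $\R^d$. The $A_l$ are elliptic operators and the $W_{l,j}$ are Gaussian noises, white in time. For locally Lipschitz noise coefficients we refer to \cite{Ce}. Particle systems lead to less regular coefficients, and one would like to know how much continuity is needed for pathwise uniqueness.

For ordinary equations, Yamada and Watanabe \cite{YW} showed that it suffices to have $|g(s)-g(s')|^2\le\rho(|s-s'|)$ with $\int_{0+}ds/\rho(s)=\infty$. Kunze \cite[Theorem 3.1]{Ku} proved that this condition suffices for \eqref{eq.rds} on bounded domains, for operators with measurable coefficients, when the $W_{l,j}$ are real Brownian motions. The heat equation with bounded noise covariance had been treated in \cite[Theorem 1.6]{MPS}.

For rougher noise, the known results concern a single heat equation on the whole space with a $\gamma$-H\"older coefficient. For space-time white noise, Mytnik and Perkins \cite{MP} proved pathwise uniqueness for $\gamma>3/4$, and Mueller, Mytnik and Perkins \cite{MMP} disproved it for $\gamma<3/4$. Recently, Li, Xiong and Yang \cite{LXY} obtained uniqueness for $\gamma=3/4$. For a covariance dominated by $1+|x-y|^{-\alpha}$, Rippl and Sturm \cite{RS}, improving on \cite{MPS}, proved uniqueness for $\gamma>\frac12+\frac\alpha4$ and conjectured that this is sharp. To our knowledge, both the critical exponent and the conjecture have remained open. Pathwise uniqueness among nonnegative solutions is a different question, for which we refer to \cite{BMP,LS}.\medskip

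In this article we determine the exact condition. For noise with a singularity of order $\alpha\in[0,2)$, it is
\begin{equation}\label{eq.yw}\tag{$\mathrm{YW}_\alpha$}
\int_0^1\Big(\frac{s^\alpha}{\rho(s)}\Big)^{\frac{2}{2-\alpha}}\,ds=\infty .
\end{equation}
Theorem \ref{t.unique} states that \eqref{eq.yw} implies pathwise uniqueness for \eqref{eq.rds}. This holds on bounded Lipschitz domains for operators with measurable coefficients, and on $\R^d$ for the Laplacian. Theorem \ref{t.iff} states that, for the Laplacian, no nondecreasing $\rho$ violating \eqref{eq.yw} guarantees uniqueness.

For $\alpha=0$ we recover the uniqueness theorem of \cite{Ku}. For space-time white noise the condition reads $\int_0^1 s^2\rho(s)^{-2}\,ds=\infty$. It covers the uniqueness results of \cite{MP,LXY} and also coefficients that are not $3/4$-H\"older: the modulus $s^{3/4}\log^\beta(1/s)$ is admissible if and only if $\beta\le1/4$. For Riesz noise, uniqueness holds for $\gamma$-H\"older coefficients if and only if $\gamma\ge\frac12+\frac\alpha4$. This settles the critical case and proves the conjecture of \cite{RS}.

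The uniqueness proof rests on an inequality of Kato type. The difficulty is that rough noise has infinite quadratic variation at each point. The authors of \cite{MPS,MP,RS} mollify the solution and study its regularity near its zeros, while \cite{LXY} compares with a linear equation on short time intervals. We regularize the Yamada--Watanabe functional instead, by a Moreau--Yosida approximation in $H^{-1}$. Such approximations are classical in the theory of porous media equations \cite{Br,BDR}. In our setting, the dissipation of the regularized functional absorbs the It\^o correction except on a single band of values of the solution.

For nonuniqueness, we take from \cite{MMP} the ideas of injecting mass of alternating sign and of biasing the measure by the injected mass. We combine them with a Feynman--Kac representation and a hitting estimate that is linear in the expected mass. The hitting estimate is a quantitative form of the compact support property, and the use of H\"older bounds in its proof goes back to \cite{Kr}; see also \cite{HKY}.\smallskip

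Section \ref{s.prelim} contains the assumptions and some standard estimates. We prove uniqueness in Section \ref{s.unique} and deduce positivity and existence in Sections \ref{s.pos} and \ref{s.ex}. Section \ref{s.nec} shows that \eqref{eq.yw} is necessary, and Section \ref{s.examples} gives examples.

\section{Preliminaries}\label{s.prelim}

We write $P\lesssim Q$ if $P\le CQ$ for an inessential constant $C$, and $B_R=B(0,R)$. Functions on $\OO$ are extended by zero, and $\la\cdot,\cdot\ra$ is the pairing of $L^2(\OO)$. We drop the index $l$ when we consider a single equation.

\subsection{The differential operators}
\begin{itemize}
\item[(A)] Either $\OO$ is a bounded Lipschitz domain and $A_l=\dv(a_l\nabla\,\cdot\,)$ with conormal boundary conditions, where $a_l$ is bounded, measurable, symmetric and uniformly elliptic; or $\OO=\R^d$ and $A_l=\Delta$.
\end{itemize}
Thus $-A$ is associated with the form $\fa[\phi,\psi]=\int a\nabla\phi\cdot\nabla\psi$ on $H^1(\OO)$, and we put $\fa[\phi]=\fa[\phi,\phi]$. The semigroup $S$ generated by $A$ is positive and satisfies $S(t)1=1$. On bounded time intervals, its kernel is bounded by a multiple of $k_t(x-y)$, where $k_t(x)=t^{-d/2}e^{-c|x|^2/t}$ \cite[Chapter 6]{Ou}. For bounded $\OO$, the semigroup is strongly continuous on $C(\overline\OO)$ and maps $L^2(\OO)$ into $C(\overline\OO)$ \cite{FT}.

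\subsection{The reaction term}
\begin{itemize}
\item[(F)] The functions $f_l:\overline\OO\times\R^r\to\R$ are measurable, $f_l(\cdot,0)$ is bounded, and $f_l(x,\cdot)$ is locally Lipschitz, uniformly in $x$. If $\OO=\R^d$, we require a global Lipschitz constant.
\end{itemize}
Bounded zero order terms of $A_l$ can be included in $f_l$.

\subsection{The noise term}
Let $0\le\alpha<2$ and $\alpha\le d$. Let $\Gamma\ge0$ be a symmetric Borel measure on $\R^d$ with
\begin{equation}\label{eq.gamma}
\Gamma(B(x,R))\lesssim R^{d-\alpha}+R^d\qquad(x\in\R^d,\ R>0),
\end{equation}
and put $\|\phi\|_\Gamma^2=\iint\phi(x)\phi(x+z)\,\Gamma(dz)\,dx$. For functions supported in a fixed bounded set we have $\|\phi\|_\Gamma\lesssim\|\phi\|_2$.

An \emph{$\alpha$-noise} is a series $W=\sum_ke_k\beta_k$, with independent Brownian motions $\beta_k$ and $e_k\in L^2_{\rm loc}(\overline\OO)$, such that $\sum_k\la\phi,e_k\ra^2\le\|\,|\phi|\,\|_\Gamma^2$ for all $\phi\in L^2(\OO)$ with bounded support.

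\begin{example}
A real Brownian motion is a $0$-noise, with $\Gamma$ the Lebesgue measure. Space-time white noise in $d=1$ is a $1$-noise, with $\Gamma=\delta_0$. A noise whose covariance kernel is bounded in modulus by $C(1+|x-y|^{-\alpha})$, where $\alpha<2\wedge d$, is an $\alpha$-noise.
\end{example}

\begin{itemize}
\item[(G)] The $W_{l,j}$ are independent. For each $l$ they are $\alpha_l$-noises with a common measure $\Gamma_l$. The map $g_l=(g_{l,j})_j:\overline\OO\times\R\to\ell^2$ is measurable and $g_l(\cdot,0)$ is bounded. For every $m$ there is a nondecreasing $\rho=\rho_{l,m}:(0,1]\to(0,\infty)$ satisfying \eqref{eq.yw} with $\alpha=\alpha_l$, such that
\[
|g_l(x,s)-g_l(x,s')|^2\le\rho(|s-s'|)\qquad\text{if } |x|,|s|,|s'|\le m \text{ and } 0<|s-s'|\le1 .
\]
\end{itemize}
The setting of \cite{Ku} is the case where all $W_{l,j}$ are real Brownian motions. Dividing the interval between $s$ and $s'$ into pieces of length at most $\eps$, we get for $|x|,|s|,|s'|\le m$
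\begin{equation}\label{eq.chain}
|g_l(x,s)-g_l(x,s')|\le(1+|s-s'|/\eps)\,\rho(\eps)^{1/2}\qquad(0<\eps\le1).
\end{equation}

For an $\ell^2$-valued function $h$ we write $h\,dW=\sum_jh_j\,dW_j=\sum_kz_k\,d\beta_k$, where $(z_k)$ enumerates the products of $h_j$ with the functions in the series for $W_j$. By Cauchy--Schwarz in $j$,
\begin{equation}\label{eq.qv}
\sum_k\la z_k,\phi\ra^2\le\big\|\,|h|\,|\phi|\,\big\|_\Gamma^2 .
\end{equation}
Let $L$ be an operator whose kernel is bounded in modulus by $Ck_t(x-y)$, where $t\le T$. Then
\begin{equation}\label{eq.kernel}
\sum_k|Lz_k(y)|^2\lesssim t^{-\alpha/2}\,(k_{2t}*|h|^2)(y).
\end{equation}
To see this, use \eqref{eq.qv} and symmetry to replace $|h(x)||h(x+z)|$ by $|h(x)|^2$. Then note that $k_t(x)k_t(x-z)\lesssim k_{2t}(x)k_{4t}(z)$, and that $\int k_{4t}\,d\Gamma\lesssim t^{-\alpha/2}$ by \eqref{eq.gamma}.

\begin{lem}\label{l.conv}
Let $0<\theta<\frac12-\frac\alpha4$, $p>(d+2)/\theta$ and $T>0$. For progressive $h$, the convolution $S\diamond h(t)=\int_0^tS(t-s)h(s)\,dW(s)$ satisfies
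\[
\E\sup_{t\le T,\,x\in\overline\OO}e^{-|x|}|S\diamond h(t,x)|^p\lesssim\E\int_0^T\!\!\int_\OO|h|^pe^{-|x|}\,dx\,dt .
\]
Convolutions for which the right-hand side stays bounded are tight in $C([0,T]\times\overline\OO)$, with the topology of locally uniform convergence. If $\OO=\R^d$, we also have $\E\sup_{t\le T}\|S\diamond h(t)\|_{C^\theta}^p\lesssim\E\int_0^T\|h\|_p^p\,dt$.
\end{lem}

\begin{proof}
We use the factorization $S\diamond h(t)=c_\theta\int_0^t(t-s)^{\theta-1}S(t-s)Y(s)\,ds$, where $Y(t)=\int_0^t(t-s)^{-\theta}S(t-s)h(s)\,dW(s)$; see \cite[Chapters 5 and 8]{DZ}. Since $2\theta+\alpha/2<1$, Burkholder's inequality, \eqref{eq.kernel} and Young's inequality bound $Y$ by $h$ in $L^p(\Omega\times(0,T)\times\OO)$, with or without the weight $e^{-|x|}$.

The kernel bound gives $\|e^{-|x|/p}S(t)\phi\|_\infty\lesssim t^{-d/2p}\|e^{-|x|/p}\phi\|_p$. On $\R^d$ we also have $\|S(t)\phi\|_{C^\theta}\lesssim t^{-\theta/2-d/2p}\|\phi\|_p$. H\"older's inequality now yields both estimates. For $t>0$, the operator $S(t)$ is compact from the weighted $L^p$ space to $C(\overline\OO)$. Hence the map $Y\mapsto S\diamond h$ is compact, which gives tightness.
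\end{proof}

\subsection{Solution concepts}
Put $\|u\|_E=\sup_xe^{-|x|}|u(x)|$. All filtrations satisfy the usual conditions.

\begin{defn}
A \emph{solution} of \eqref{eq.rds} consists of a stochastic basis carrying the noises and an adapted field $u$, continuous on $[0,\infty)\times\overline\OO$, such that $\|u(t)\|_E$ is almost surely locally bounded in $t$ and
\[
d\la u_l,\phi\ra=\big[\la u_l,A_l\phi\ra+\la f_l(\cdot,u),\phi\ra\big]\,dt+\la g_l(\cdot,u_l)\,dW_l,\phi\ra .
\]
Here $\phi$ ranges over $\mathsf D(A_l)$ if $\OO$ is bounded, and over $C_c^\infty(\R^d)$ otherwise. \emph{Pathwise uniqueness} means that two solutions with the same basis, noises and initial value are indistinguishable.
\end{defn}

For Lipschitz coefficients, Picard iteration in the mild formulation gives a solution that is a function of the noise and the initial value. We pass to other coefficients by the usual compactness argument.

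Let $\varphi_n\ge0$ be even, smooth, compactly supported mollifiers. If $W$ is an $\alpha$-noise on $\R^d$, then $\varphi_n*W$ is an $\alpha$-noise with measure $\varphi_n*\varphi_n*\Gamma$, and \eqref{eq.gamma} holds uniformly in $n$.

\begin{lem}\label{l.compact}
Let $u_n$ solve the finite system
\[
du_n=[Au_n+f(x,u_n)]\,dt+g_n(t,x,u_n)\,dW_n+dJ_n,\qquad u_n(0)=\xi,
\]
where $\xi$ is uniformly bounded and continuous, and either $W_n=W$ or $W_n=\varphi_n*W$. Assume that $f$ and each $g_n$ are Lipschitz in $u$, that they have linear growth uniformly in $n$, and that $g_n\to g$ locally uniformly. Assume that the $J_n$ are deterministic step functions of $t$ alone which converge uniformly to a step function $J$.

Then $\sup_n\E\sup_{t\le T}\|u_n(t)\|_E^p<\infty$ for all $p$ and $T$, and the fields $u_n-J_n$ are tight. Every limit point in law of $(u_n,W)$ solves the system with data $(f,g,W,J)$.
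\end{lem}

\begin{proof}
We have $u_n=J_n+S\xi+S*f(u_n)+S\diamond g_n(u_n)$. By \eqref{eq.kernel} and Gronwall's lemma, $\E|u_n(t,x)|^p$ is bounded uniformly in $n$, $x$ and $t\le T$. Lemma \ref{l.conv} and its analogue for deterministic convolutions give the moment bound and tightness.

Pass to a Skorokhod representation of a convergent subsequence. The stochastic term in the weak formulation is the integral of $g_n(u_n)\phi$, or of its mollification, against $W$. These integrands converge to $g(u)\phi$ in $L^2$ and are supported in a fixed bounded set. By \eqref{eq.qv}, all terms of the weak formulation converge.
\end{proof}

\section{Pathwise uniqueness}\label{s.unique}

The main step is the following inequality. In it, $\dv\mathbf b$ denotes the functional $\phi\mapsto-\int\mathbf b\cdot\nabla\phi$ on $H^1(\OO)$. This term is needed only to treat $\R^d$.

\begin{prop}\label{p.kato}
Let $\OO$ be bounded and let $\tau$ be a bounded stopping time. Suppose that the continuous adapted field $v$ satisfies
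\[
dv=[Av+b+\dv\mathbf b]\,dt+h\,dW\qquad\text{on }[0,\tau]
\]
in the weak sense, where $b,\mathbf b,h$ are progressive and $v,b,\mathbf b$ are uniformly bounded. Suppose that
\begin{equation}\label{eq.h}
|h|\le(1+|v|/\eps)\,\rho(\eps)^{1/2}\qquad\text{for all }\eps\in(0,1],
\end{equation}
where $\rho$ satisfies \eqref{eq.yw}. Let $\chi\in C^2(\overline\OO)\cap\mathsf D(A)$ satisfy $0\le\chi\le1$, and assume $\mathbf b=0$ on $\supp\chi$. Then
\begin{equation}\label{eq.kato}
\E\la v(\tau)^+,\chi\ra\le\E\la v(0)^+,\chi\ra+\E\int_0^\tau\big[\la v^+,A\chi\ra+\la b^+\one_{\{v\ge0\}},\chi\ra\big]\,dt .
\end{equation}
\end{prop}

\begin{proof}
We have $\la(\lambda-A)^{-1}z,z\ra=2\int_0^\infty e^{-2\lambda t}\|S(t)z\|_2^2\,dt$. Hence \eqref{eq.kernel} and the contractivity of $S$ give a constant $C_0$, independent of $h$, with
\begin{equation}\label{eq.trace}
\sum_k\la(\lambda-A)^{-1}z_k,z_k\ra\le C_0\lambda^{\frac\alpha2-1}\|h\|_2^2\qquad(\lambda\ge1).
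\end{equation}
In particular, $\int h\,dW$ is a continuous martingale in the dual space $H^{-1}$ of $H^1=H^1(\OO)$. For $\eps\in(0,1]$ we put
\[
\lambda=\lambda(\eps)=\max\Big\{1,\big(98C_0\rho(\eps)/\eps^2\big)^{\frac2{2-\alpha}}\Big\},\qquad\delta=\frac\eps{3\lambda}.
\]
A further parameter $\kappa\in(0,\eps]$ will be chosen in Step 3.\medskip

{\it Step 1: The functional.}
Take a smooth convex function $\Theta$ with $\Theta=0$ on $(-\infty,\eps]$, $\Theta'=1$ on $[2\eps,\infty)$ and $\Theta''\le2/\eps$. Then $s^+-2\eps\le\Theta(s)\le s^+$. Let $\Psi(x,\cdot)$ be the Legendre transform of $s\mapsto\chi(x)\Theta(s)+\kappa s^2/2$. Its derivative $\zeta(x,\cdot)$ is the inverse of $s\mapsto\chi(x)\Theta'(s)+\kappa s$, and $\eps/3\le\partial_s\zeta\le1/\kappa$. For $v\in H^{-1}$ define
\[
\Phi(v)=\max_{\phi\in H^1}\Big\{\la v,\phi\ra-\int_\OO\Psi(x,\phi(x))\,dx-\frac\delta2\fa[\phi]\Big\}\ \ge0 .
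\]
The maximizer $y=y(v)$ and the function $w=\zeta(\cdot,y)\in H^1$ are determined by
\begin{equation}\label{eq.el}
w-\delta Ay=v,\qquad y=\chi\Theta'(w)+\kappa w .
\end{equation}

The map $y\mapsto\zeta(\cdot,y)-\delta Ay$ from $H^1$ to $H^{-1}$ is Lipschitz and strongly monotone. It has a uniformly continuous derivative, because $\partial_s\zeta$ is bounded and Lipschitz and $H^1\subset L^p$ for some $p>2$. By the inverse function theorem, $\Phi\in C^2(H^{-1})$, and $\Phi''$ is bounded and uniformly continuous. Explicitly,
\[
\Phi'(v)=y,\qquad\Phi''(v)=\delta^{-1}(\mu-A)^{-1},\qquad\text{where }\mu=\frac1{\delta(\chi\Theta''(w)+\kappa)}\ge\lambda .
\]

Let $v\in L^2$. The Fenchel--Young inequality gives $\Phi(v)\le\la v^+,\chi\ra+\kappa\|v\|_2^2/2$. If $\phi\in H^1$ and $0\le\phi\le1$, then $\Psi(x,\chi\phi)\le2\eps$, so that $\Phi(v)\ge\la v,\chi\phi\ra-2\eps|\OO|-\delta\fa[\chi\phi]/2$. It follows that
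\begin{equation}\label{eq.limit}
\Phi(v)\to\la v^+,\chi\ra\quad\text{as }\eps\to0,\text{ boundedly on bounded subsets of }L^2 .
\end{equation}

For $v\in L^2$, \eqref{eq.el} shows that $y\in\mathsf D(A)$ and that $v\mapsto Ay=(w-v)/\delta$ is Lipschitz on $L^2$. The process $S(1/n)v$ is an It\^o process in $H^{-1}$. We apply It\^o's formula to it, move $A$ onto $y$, and let $n\to\infty$. By dominated convergence,
\begin{equation}\label{eq.ito}
\E\Phi(v(\tau))=\E\Phi(v(0))+\E\int_0^\tau(I_1+I_2)\,dt,
\end{equation}
where
\[
I_1=\la v,Ay\ra+\la b,y\ra-\int_\OO\mathbf b\cdot\nabla y,\qquad I_2=\frac1{2\delta}\sum_k\la(\mu-A)^{-1}z_k,z_k\ra .
\]

{\it Step 2: The estimate of $I_1$.}
Put $D=\delta^{-1}\|v-w\|_2^2$. By \eqref{eq.el} and the chain rule,
\[
\la v,Ay\ra=-\fa[w,y]-D\le-\kappa\fa[w]-\fa[\Theta(w),\chi]-D .
\]
Moreover, $-\fa[\Theta(w),\chi]=\la\Theta(w),A\chi\ra\le\la v^+,A\chi\ra+C(\eps+\|v-w\|_2)$. Outside $\supp\chi$ we have $y=\kappa w$, so $-\int\mathbf b\cdot\nabla y\le\kappa\fa[w]+C\kappa$.

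Fix $\eta>0$. If $v<-\eta$ and $\Theta'(w)>0$, then $|v-w|>\eta$. Therefore
\[
\la b,y\ra\le\la b^+\one_{\{v\ge-\eta\}},\chi\ra+C\eta^{-2}\|v-w\|_2^2+C\kappa(1+\|v-w\|_2).
\]
Since $\|v-w\|_2^2\le\eps D$, we obtain for all sufficiently small $\eps$
\begin{equation}\label{eq.I1}
I_1\le\la v^+,A\chi\ra+\la b^+\one_{\{v\ge-\eta\}},\chi\ra-\tfrac12D+C\sqrt\eps .
\end{equation}

{\it Step 3: The estimate of $I_2$.}
Let $U=\{\eps<w<2\eps\}$. Then $I_2\le\delta^{-1}(\mathcal T_U+\mathcal T_{U^c})$, where
\[
\mathcal T_G=\sum_k\la(\mu-A)^{-1}\one_Gz_k,\one_Gz_k\ra .
\]
At a point of $U$, either $|v-w|\ge\eps/2$, and then $1+|v|/\eps\le7|v-w|/\eps$; or $\eps/2<v<5\eps/2$, and then $1+|v|/\eps\le7$. So \eqref{eq.h} gives
\[
|h|^2\le49\rho(\eps)\big(\eps^{-2}|v-w|^2+\one_{\{\eps/2<v<5\eps/2\}}\big)\qquad\text{on }U .
\]
We have $(\mu-A)^{-1}\le(\lambda-A)^{-1}$ as quadratic forms. Applying \eqref{eq.trace} to $\one_Uh$ and using the definition of $\lambda$, we find
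\begin{equation}\label{eq.TU}
\delta^{-1}\mathcal T_U\le\tfrac12D+\tfrac32\eps\lambda\,\big|\{\eps/2<v<5\eps/2\}\big| .
\end{equation}

Next let $P(t)=e^{t(A-\mu)}$, so that $\mathcal T_{U^c}=2\int_0^\infty\sum_k\|P(t)\one_{U^c}z_k\|_2^2\,dt$. By Trotter's formula, the kernel of $P(t)$ lies between $0$ and that of $e^{-t}S(t)$. As $h$ is bounded, \eqref{eq.kernel} bounds the integrand by $Ce^{-2t}(1+t^{-\alpha/2})$.

For a second bound, note that $\mu=1/(\delta\kappa)\ge1/\kappa$ on $U^c$. By the spectral theorem,
\[
\|\one_{U^c}P(t/2)\phi\|_2^2\le\kappa\la(\mu-A)P(t/2)\phi,P(t/2)\phi\ra\le\kappa t^{-1}\|\phi\|_2^2 .
\]
Together with \eqref{eq.qv}, this gives
\[
\sum_k\|P(t)\one_{U^c}z_k\|_2^2\lesssim\|P(t)\one_{U^c}\|_{\rm HS}^2\le\kappa t^{-1}\|S(t/2)\|_{\rm HS}^2 .
\]
Both bounds are deterministic. By dominated convergence we can choose $\kappa=\kappa(\eps)$ so small that $\delta^{-1}\mathcal T_{U^c}\le\eps$.\medskip

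{\it Step 4: Conclusion.}
The terms $\pm D/2$ in \eqref{eq.I1} and \eqref{eq.TU} cancel. In view of \eqref{eq.limit} and \eqref{eq.ito}, it remains to show that
\begin{equation}\label{eq.liminf}
\liminf_{\eps\to0}\eps\lambda(\eps)\pi(\eps)=0,\qquad\text{where }\pi(\eps)=\E\int_0^\tau\big|\{\eps/2<v<5\eps/2\}\big|\,dt .
\end{equation}
Indeed, \eqref{eq.kato} then follows by letting $\eps\to0$ along a suitable sequence, and then $\eta\to0$.

Suppose that \eqref{eq.liminf} fails. Since $\pi$ is bounded, $\lambda(\eps)>1$ for all small $\eps$. For these $\eps$,
\[
\frac{\pi(\eps)}\eps\gtrsim\frac1{\eps^2\lambda(\eps)}\gtrsim\Big(\frac{\eps^\alpha}{\rho(\eps)}\Big)^{\frac2{2-\alpha}} .
\]
But Fubini's theorem gives $\int_0^1\pi(\eps)\,d\eps/\eps\le|\OO|\,\E\tau\,\log5<\infty$. This contradicts \eqref{eq.yw}.
\end{proof}

\begin{thm}\label{t.unique}
Under {\rm(A)}, {\rm(F)} and {\rm(G)}, the system \eqref{eq.rds} is pathwise unique.
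\end{thm}

\begin{proof}
Let $u,u'$ be solutions with the same noises and initial value. Put
\[
\tau=t\wedge\inf\{s:\|u(s)\|_E\vee\|u'(s)\|_E>m\}.
\]
The difference $v=u_l-u_l'$ satisfies $dv=[A_lv+b]\,dt+h\,dW_l$, with $|b|\le L_m\sum_j|u_j-u_j'|$ before $\tau$. By \eqref{eq.chain}, the bound \eqref{eq.h} holds on each bounded subset of $\OO$, with a suitable $\rho$. Let $\chi=1$ if $\OO$ is bounded, and $\chi(x)=\exp(-2\sqrt{1+|x|^2})$ otherwise. We claim that
\begin{equation}\label{eq.kato2}
\E\la v(\tau)^+,\chi\ra\le\E\la v(0)^+,\chi\ra+\E\int_0^\tau\la Cv^++b^+\one_{\{v\ge0\}},\chi\ra\,ds .
\end{equation}

For bounded $\OO$, this is Proposition \ref{p.kato}. For $\OO=\R^d$, first take $\chi_0\in C_c^\infty$ with $0\le\chi_0\le1$. Choose $\chi_1\in C_c^\infty$ with $0\le\chi_1\le1$ and $\chi_1=1$ near $\supp\chi_0$. On a large ball with Neumann conditions, $\tilde v=\chi_1v$ solves
\[
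d\tilde v=\big[\Delta\tilde v+\chi_1b+v\Delta\chi_1-2\dv(v\nabla\chi_1)\big]\,dt+\chi_1h\,dW_l ,
\]
and the pair $(\tilde v,\chi_1h)$ satisfies \eqref{eq.h}. Proposition \ref{p.kato} gives \eqref{eq.kato} for $v$ and $\chi_0$. Now let $\chi_0$ run through cutoffs of $\chi$. Since $|v|+|b|\lesssim e^{|x|}$ and $|\nabla\chi|+|\Delta\chi|\lesssim\chi$, we obtain \eqref{eq.kato2}.

Add the inequalities \eqref{eq.kato2} for $\pm(u_l-u_l')$, $l=1,\dots,r$. Gronwall's lemma shows that $u(\tau)=u'(\tau)$ almost surely. Let $m\to\infty$ and use the continuity of the paths.
\end{proof}

\begin{rem}
The coefficients enter only through the bounds on $b$ and $h$. They may therefore depend progressively on time and chance, provided (F) and (G) hold uniformly on bounded time intervals. The proof also applies to solutions that are given only up to a stopping time.
\end{rem}

\section{Positivity}\label{s.pos}

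Part (a) of the next theorem extends the positivity result of \cite{Ku} to rough noise. Part (b) will be used in Section \ref{s.nec}.

\begin{thm}\label{t.pos}
Assume {\rm(A)}, {\rm(F)} and {\rm(G)}.
\begin{itemize}
\item[(a)] Suppose that $g_l(x,0)=0$, and that $f_l(x,s)\ge0$ whenever $s\in[0,\infty)^r$ and $s_l=0$. Then solutions with nonnegative initial values remain nonnegative.
\item[(b)] Let $r=1$. Suppose that $u$ and $u'$ solve \eqref{eq.rds} with the same noise up to a stopping time, with additional progressive drifts $b_0\le b_0'$ whose $E$-norms are locally bounded in time. If $u(0)\le u'(0)$, then $u\le u'$ up to that time.
\end{itemize}
\end{thm}

\begin{proof}
After localization, the derivation of \eqref{eq.kato2} applies to $v=-u_l$ in (a) and to $v=u-u'$ in (b). Consider the set $\{v\ge0\}$. In (a), we have there $b=-f_l(x,u)\le-f_l(x,u^+)+L\sum_ju_j^-\le L\sum_ju_j^-$. In (b), we have there $b\le Lv^+$. In both cases Gronwall's lemma finishes the proof.
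\end{proof}

\section{Existence of solutions}\label{s.ex}

The one-sided growth condition below is satisfied by the reaction terms of \cite{Ku}.

\begin{thm}\label{t.ex}
Assume {\rm(A)}, {\rm(F)} and {\rm(G)}, with $\OO$ bounded. Suppose that
\[
\operatorname{sgn}(s_l)f_l(x,s)\le K(1+\max_j|s_j|)\qquad\text{and}\qquad|g_l(x,s_l)|\le K(1+|s_l|).
\]
Then, on any stochastic basis carrying the noises, \eqref{eq.rds} has a unique solution for every $\mathcal F_0$-measurable initial value $\xi$ in $C(\overline\OO)^r$.
\end{thm}

\begin{proof}
By localization we may assume that $\xi$ is uniformly bounded. Truncate the arguments of $f$ and $g$ at level $m$. Condition \eqref{eq.yw} forces $\rho(0+)=0$, so mollification approximates the truncated $g$ uniformly by Lipschitz maps. Lemma \ref{l.compact} gives a solution of the truncated system. By Theorem \ref{t.unique} and the Yamada--Watanabe theorem \cite{Kurtz}, this solution exists on the given basis. For different $m$, the solutions agree up to the exit time $\tau_m$ from $[-m,m]^r$. They define a solution $u$ up to $\sup_m\tau_m$.

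Fix $t\le T$ and put $Z_l=S_l\diamond(\one_{[0,\tau_m]}g_l(u_l))$. Then $y=u_l-Z_l$ solves $\partial_sy=A_ly+f_l(x,u)$ on $[0,t\wedge\tau_m]$. Let
\[
k(s)=\|\xi\|_\infty+\sup_{[0,t]}\|Z_l\|_\infty+K\int_0^s(1+\|u(s')\|_\infty)\,ds' .
\]
Where $y>k$ we have $u_l>0$, and hence $f_l(x,u)\le k'$. Testing with $(y-k)^+$ gives $y\le k$, and in the same way $y\ge-k$. Lemma \ref{l.conv} and Gronwall's lemma now bound $\E\sup_{s\le T\wedge\tau_m}\|u(s)\|_\infty^p$ uniformly in $m$. Thus $\tau_m\to\infty$.
\end{proof}

\section{Necessity of the integral condition}\label{s.nec}

In this section $r=1$, $f=0$ and $A=\Delta$, either on $\R^d$ or on a bounded Lipschitz domain with Neumann conditions. There is a single noise, about which we assume the following.
\begin{itemize}
\item[(H)] $W$ is a homogeneous noise on $\R^d$ with $\E\la W(t),\phi\ra^2=t\|\phi\|_\Gamma^2$. The positive definite measure $\Gamma\ge0$ satisfies \eqref{eq.gamma}, and $\Gamma(B_R)\gtrsim R^{d-\alpha}$ for $R\le1$.
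\end{itemize}
This covers a real Brownian motion, space-time white noise in $d=1$, and the Riesz noises $\Gamma(dz)=|z|^{-\alpha}dz$ with $0<\alpha<2\wedge d$. We first consider coefficients $\sigma(|u|)$ of the following type.
\begin{itemize}
\item[(R)] The function $\sigma:[0,\infty)\to[0,\infty)$ is continuous, nondecreasing and positive on $(0,\infty)$. For some $0<\gamma_0\le\gamma_1<1$ we have $\sigma(ts)\lesssim\max\{t^{\gamma_0},t^{\gamma_1}\}\sigma(s)$ for all $s,t>0$.
\end{itemize}

\begin{thm}\label{t.non}
Assume {\rm(H)} and {\rm(R)}, and suppose that $\rho=\sigma^2$ violates \eqref{eq.yw}. Then
\begin{equation}\label{eq.she}
du=\Delta u\,dt+\sigma(|u|)\,dW,\qquad u(0)=0,
\end{equation}
has a solution that is nonzero with positive probability. In particular, pathwise uniqueness and uniqueness in law both fail.
\end{thm}

We need a hitting estimate for nonnegative solutions. For $z=(t,x)$, put $Q(z,R)=(t-R^2,t+R^2)\times B(x,R)$.

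\begin{lem}\label{l.hit}
Assume {\rm(H)} and {\rm(R)}. Let $\Lambda\ge1$, $R\le1$ and $\eps>0$ satisfy $\Lambda^{-1}\le\sigma(\eps)^2R^{2-\alpha}/\eps^2\le\Lambda$. Let $0\le V'\le V$ be continuous adapted fields on the closure of $Q(z,R)$, such that $\sup V$ has all moments and $dV=\Delta V\,dt-\sigma(V)\,dW$ in $Q(z,R)$. Then
\[
\P\big(V'\equiv0\text{ on }Q(z,R),\ V\not\equiv0\text{ on }Q(z,R/2)\big)\le\frac C\eps\,\sup_{Q(z,R)}\E(V-V'),
\]
where $C$ depends only on $\Lambda$, $\sigma$ and $\Gamma$.
\end{lem}

\begin{proof}
Rescale time by $R^2$, space by $R$ and the fields by $\eps$. This replaces $\Gamma$ by $R^{\alpha-d}\Gamma(R\,\cdot)$, which satisfies (H) uniformly in $R$. It replaces $\sigma$ by $R^{1-\alpha/2}\eps^{-1}\sigma(\eps\,\cdot)$. We may thus assume $z=0$, $R=\eps=1$ and
\begin{equation}\label{eq.sigma}
\sigma(s)\lesssim s^{\gamma_0}+s\quad(s\ge0),\qquad\sigma(s)\gtrsim s^{\gamma_1}\quad(s\le1).
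\end{equation}
Write $Q_R=Q(0,R)$ and $m(t)=\int_{B_1}V(t)\,dx$. Let $\tau=1\wedge\inf\{t\ge-1:V'(t)\not\equiv0\text{ on }B_1\}$, and put
\[
\mathcal M=\E\int_{-1}^\tau m\,dt\lesssim\sup_{Q_1}\E(V-V').
\]
It suffices to prove that $\P(\tau=1,\ V\not\equiv0\text{ on }Q_{1/2})\lesssim\mathcal M$.\medskip

{\it Step 1: A H\"older bound.}
Let $\tau_1$ be the minimum of $\tau$ and the first time at which $\int_{-1}^tm\,ds=1$. Then $\P(\tau_1<\tau)\le\mathcal M$. Take $\theta,p$ as in Lemma \ref{l.conv}, with $p$ a large integer and $p\gamma_0\ge1$. Let $\psi_0\in C_c^\infty(Q_1)$ satisfy $0\le\psi_0\le1$ and $\psi_0=1$ on $Q_{7/8}$. Put $\psi_1=\psi_0^{2p}$ and $Z=\psi_1V$. On $\R^d$ we have $Z(-1)=0$ and
\[
dZ=\big[\Delta Z+V(\partial_t+\Delta)\psi_1-2\dv(V\nabla\psi_1)\big]\,dt-\psi_1\sigma(V)\,dW .
\]
The derivatives of $\psi_1$ that occur here are bounded by $C\psi_0^{2p-2}$, and $(\psi_0^{2p-2}V)^p=Z^{p-1}V$. By \eqref{eq.sigma}, also $(\psi_1\sigma(V))^p\lesssim(1+Z^{p-1})V$.

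Let $Z^*=\sup_{t\le\tau_1}\|Z(t)\|_{C^\theta}$ and $M=\int_{-1}^{\tau_1}m\,dt\le1$. We apply Lemma \ref{l.conv} to the stochastic term and the bound $\|S(t)\dv\|_{L^p\to C^\theta}\lesssim t^{-(1+\theta+d/p)/2}$ to the divergence term. This shows that $\E(Z^*)^p$ is finite and that
\[
\E(Z^*)^p\le C\,\E\big[(1+(Z^*)^{p-1})M\big]\le\tfrac12\E(Z^*)^p+C'\,\E[M+M^p].
\]
Hence $\E(Z^*)^p\lesssim\mathcal M$. For $\tau_2=\tau_1\wedge\inf\{t:\|Z(t)\|_{C^\theta}>1\}$ we obtain $\P(\tau_2<\tau)\lesssim\mathcal M$.\medskip

{\it Step 2: A singular test function.}
Let $\nu=(1-\gamma_1)\theta/(\theta+d)$ and $a=\max\{2d,4/\nu\}$. Take a smooth $\zeta$ with values in $[0,1]$ which is $0$ on $Q_{1/2}$ and $1$ outside $Q_{3/4}$. For $\eta\in(0,1)$ put
\[
\psi=(\zeta+\eta)^{-a}-(1+\eta)^{-a},\qquad X(t)=\la V(t),\psi(t)\ra,\qquad Y(t)=\int_{\{\psi(t)\ge1\}}V\psi^{1+\nu/2}\,dx .
\]
The constants below do not depend on $\eta$. We have $X(-1)=0$ and $X\le Y+m$. Since $|(\partial_t+\Delta)\psi|\lesssim(1+\psi)^{1+2/a}\one_{Q_{3/4}}$, the drift of $X$ is at most $C(Y+m)$.

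Let $t<\tau_2$, and let $x$ be a point with $\psi(t,x)\ge1$ and $V(t,x)>0$. Then $V(t,x)\le1$. On a ball around $x$ of radius $cV(t,x)^{1/\theta}\psi(t,x)^{-1/a}$, both $V(t,\cdot)$ and $\psi(t,\cdot)$ are at least half their values at $x$. Thus $X\gtrsim V^{1+d/\theta}\psi^{1/2}$ at $(t,x)$. By \eqref{eq.sigma},
\[
\sigma(V)/V\gtrsim V^{\gamma_1-1}\gtrsim\psi^{\nu/2}X^{-\nu}\quad\text{at }(t,x).
\]
Integration gives $\la\sigma(V),\psi\ra\gtrsim X^{-\nu}Y$ whenever $X>0$.

If $\phi\ge0$ is supported in $B_1$, then $\phi*\one_{B_3}\ge\|\phi\|_1\one_{B_2}$. The seminorm $\|\cdot\|_\Gamma$ is translation invariant, and it is monotone on nonnegative functions. Hence
\[
|B_3|\,\|\phi\|_\Gamma\ge\|\phi*\one_{B_3}\|_\Gamma\ge\|\phi\|_1\big(|B_1|\,\Gamma(B_1)\big)^{1/2}.
\]
Taking $\phi=\sigma(V)\psi$, we conclude that $d[X]\ge cX^{-2\nu}Y^2\,dt$ on $\{t<\tau_2,\ X>0\}$.

Let $F(s)=s-s^{1+\nu}/(1+\nu)$. As long as $t<\tau_2$ and $X\le1/2$, It\^o's formula bounds the drift of $F(X)$ by
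\[
C(Y+m)-cX^{-1-\nu}Y^2 ,
\]
where the last term is read as $0$ if $X=0$. To justify this, apply the formula to $F(X+\iota)$ and let $\iota\downarrow0$, using monotone convergence in the second order term.

If $Y\le m$, the bound is at most $2Cm$. If $Y>m$, then $X\le2Y$, so the bound is at most $(2C-cX^{-\nu}/2)Y$. This is nonpositive when $X\le s_0$, for a suitable constant $s_0\in(0,1/2)$. Stopping when $X$ reaches $s_0$, we get
\[
\P\Big(\sup_{t\le\tau_2}X(t)\ge s_0\Big)\lesssim\mathcal M .
\]
If $\tau_2=1$ and $V\not\equiv0$ on $Q_{1/2}$, then $\sup X\to\infty$ as $\eta\to0$. Fatou's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.non}]
We perturb the equation by jumps $\pm1/N$ of alternating sign, whose cumulative sum tends to zero. We show that each jump increases the expected modulus of the solution by about $1/(2N)$.\medskip

{\it Step 1: Scales and approximations.}
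Put $\eps_k=K^{-k}$ and $R_k=(\eps_k/\sigma(\eps_k))^{2/(2-\alpha)}$. By (R), we can fix $K$ so large that $R_k\lesssim R_{k+1}\le R_k/10$. By the monotonicity of $\sigma$ and the failure of \eqref{eq.yw},
\begin{equation}\label{eq.sum}
\sum_{k\ge0}\frac{R_k^2}{\eps_k}\lesssim\int_0^1\Big(\frac{s^\alpha}{\sigma(s)^2}\Big)^{\frac2{2-\alpha}}ds<\infty .
\end{equation}
Fix a ball $B(x_0,3\delta_0)\subset\OO$ with $\delta_0\le1$. Let $T=R_{k_0}^2$, where $k_0$ is a large integer with $R_{k_0}\le\delta_0$. It will be chosen in Step 4, independently of $N$.

For $N\in\mathbb N$ let $t_i=i/N$, and let $I$ be the largest index with $t_I<T$. Define
\[
J^i(t)=\frac1N\sum_{j=1}^i(-1)^j\one_{\{t\ge t_j\}},\qquad\vartheta(t)=\frac{1+t}{N^2},\qquad g_n(t,s)=\sigma_n\big((|s|-\vartheta(t))^+\big),
\]
where $\sigma_n(s)=\inf_{s'\ge0}\{\sigma(s')+n|s-s'|\}$. The $\sigma_n$ are nondecreasing and Lipschitz, vanish at $0$, and increase to $\sigma$ locally uniformly. The noise $W_n=\varphi_n*W$ has a bounded smooth covariance $q_n\ge0$. For $0\le i\le I$, let $u_n^i$ solve
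\[
du=\Delta u\,dt+g_n(t,u)\,dW_n+dJ^i,\qquad u(0)=0 .
\]
We claim that, for fixed $N$, all $1\le i\le I$ and all large $n$,
\begin{equation}\label{eq.gain}
\E|u_n^i(T,x_0)|-\E|u_n^{i-1}(T,x_0)|\ge\frac1{2N}-\frac4{N^2}.
\end{equation}

This implies the theorem. Indeed, choose such an $n=n(N)\ge N$, sum over $i$, and let $N\to\infty$. We have $|J^I|\le1/N$, and $g_{n(N)}(t,s)\to\sigma(|s|)$ locally uniformly. By Lemma \ref{l.compact}, a subsequence of $u^I_{n(N)}$ converges in law to a solution of \eqref{eq.she} with $\E|u(T,x_0)|\ge T/2$.

To prove \eqref{eq.gain}, fix $N$ and $i$, and write $t_*=t_i$ and $u_n=u_n^{i-1}$. The symmetry $(u,W)\mapsto(-u,-W)$ allows us to assume that the jump at $t_*$ is upward. The downward jumps of $u_n$ then occur at $t_{i-1},t_{i-3},\dots$. For a continuous path $\omega:[t_*,T]\to\overline\OO$, put
\[
\pi_n(\omega)=\P\Big(\min_{t_*\le t\le T}\big[u_n(t,\omega(t))+\vartheta(t)\big]\le0\Big).
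\]

{\it Step 2: Reduction to $\pi_n$.}
On $[t_*,T]$, the difference $D=u_n^i-u_n$ solves
\[
dD=\Delta D\,dt+bD\,dW_n,\qquad D(t_*)=1/N,
\]
where $b=(g_n(t,u_n+D)-g_n(t,u_n))/D$, and $b=0$ where $D=0$. We have $|b|\le n$, and $D\ge0$ by Theorem \ref{t.pos}(b). Since $g_n(t,\cdot)$ is nondecreasing on $[-\vartheta(t),\infty)$, we have $b\ge0$ wherever $u_n\ge-\vartheta$.

Let $B$ be the diffusion with semigroup $S$, that is, reflecting Brownian motion if $\OO$ is bounded \cite{FT}. We take it independent of $W$ and started at $x_0$, with law $\mathbf P$ and expectation $\mathbf E$. Put $\omega(t)=B_{T-t}$. For fixed $\omega$, let $\mathcal E(\omega)$ be the value at time $T$ of the stochastic exponential of $\int_{t_*}^{\cdot}b(s,\omega(s))\,W_n(ds,\omega(s))$. The Feynman--Kac formula states that
\begin{equation}\label{eq.fk}
D(T,x_0)=N^{-1}\,\mathbf E\,\mathcal E(\omega).
\end{equation}
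To verify it, define the right-hand side in the same way at every point $(t,x)$. The integral equation of the exponential, the stochastic Fubini theorem and the Markov property of $B$ show that this field is a mild solution of the linear equation for $D$. It has bounded second moments, and such solutions are unique.

Fix $\omega$ and let $d\P^\omega=\mathcal E(\omega)\,d\P$. By Girsanov's theorem, the noise
\[
d\widetilde W_n=dW_n-\one_{[t_*,T]}(t)\,b(t,\omega(t))\,q_n(\cdot-\omega(t))\,dt
\]
has under $\P^\omega$ the law that $W_n$ has under $\P$. Let $\tilde u$ solve the equation for $u_n$ with $\widetilde W_n$ in place of $W_n$. The field $u_n$ solves the same equation as $\tilde u$, with the additional drift $g_n(t,u_n)\,b(t,\omega(t))\,q_n(\cdot-\omega(t))$ on $[t_*,T]$. This drift is nonnegative before
\[
\tau=\inf\{t\in[t_*,T]:u_n(t,\omega(t))<-\vartheta(t)\}.
\]
By Theorem \ref{t.pos}(b), $\tilde u\le u_n$ up to time $\tau\wedge T$. Since $\tilde u$ has under $\P^\omega$ the law of $u_n$ under $\P$, it follows that $\P^\omega(\tau\le T)\le\pi_n(\omega)$. As $\omega(T)=x_0$, \eqref{eq.fk} yields
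\[
\E\big[D(T,x_0);\ u_n(T,x_0)<-\vartheta(T)\big]\le N^{-1}\mathbf E\,\pi_n(\omega).
\]

For real $u$ and $D\ge0$ we have
\[
|u+D|-|u|=D-2\min\{D,u^-\}\ge D-2\vartheta-2D\one_{\{u<-\vartheta\}} .
\]
Moreover, $\E D(T,x_0)=1/N$ and $\vartheta(T)\le2/N^2$. Thus \eqref{eq.gain} follows once we know that
\begin{equation}\label{eq.quarter}
\limsup_{n\to\infty}\mathbf E\,\pi_n(\omega)<\tfrac14 .
\end{equation}

{\it Step 3: The estimate of $\pi_n$ for a fixed path.}
Fix a path $\omega$ that stays in $B(x_0,\delta_0)$. For $k\ge k_0$, let $V_n^k$ solve
\[
dV=\Delta V\,dt-\sigma_n(|V|)\,dW_n,\qquad V(0)=0,
\]
with upward jumps $1/N$ at those of the times $t_{i-1},t_{i-3},\dots$ that are at most $t_*-9R_k^2$. Then $V_n^{k_0}=0$. For $9R_k^2\le1/N$, the field $V_n^k$ does not depend on $k$, and we call it $V_n^\infty$. At most $9NR_k^2$ of its jumps are missing from $V_n^k$. We have
\begin{equation}\label{eq.order}
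0\le V_n^k\le V_n^{k+1}\le V_n^\infty,\qquad\E(V_n^\infty-V_n^k)\le9R_k^2,\qquad u_n+\vartheta\ge-V_n^\infty .
\end{equation}
The orderings follow from Theorem \ref{t.pos}(b), applied between the jumps. For the last one, note that $-V_n^\infty-\vartheta$ solves the equation for $u_n$ with only the downward jumps and with the additional drift $-N^{-2}$.

Choose a subsequence that realizes $\limsup_n\pi_n(\omega)$ and along which these finitely many fields converge jointly in law, as in Lemma \ref{l.compact}. The limits $u$ and $V^k$ satisfy \eqref{eq.order}, and they solve the corresponding equations with $\sigma$ and $W$ on a common basis. We extend them by zero to negative times. The event defining $\pi_n$ is closed, so $\limsup_n\pi_n(\omega)$ is at most the probability that $u+\vartheta\le0$ somewhere on the graph of $\omega$.

Almost surely, this cannot happen if $V^\infty$ vanishes near the graph. Indeed, then $u+\vartheta\ge0$ near the graph. Near a zero of $u+\vartheta$ on the graph we would have $-\vartheta\le u<0$, so the noise coefficient would vanish there. Hence $(\partial_t-\Delta)(u+\vartheta)=N^{-2}$ near that point, first weakly and then classically. This is impossible at an interior minimum.

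It remains to estimate the probability that $V^\infty$ does not vanish near the graph. Put
\[
G_k=\{(t,\omega(t)):t_*\le t\le(t_*+R_k^2)\wedge T\},\qquad\mathcal N_k=\bigcup_{z\in G_k}Q(z,R_k),
\]
and let $o_k=\max_{(t,x)\in G_k}|x-\omega(t_*)|$. The set $G_{k_0}$ is the whole graph. Let $\mathcal A_k$ be the event that $V^k\equiv0$ on $\mathcal N_k$, so that $\mathcal A_{k_0}$ is certain. We use two coverings. Each has at most $C(1+o_k/R_k)^d$ members, because $R_{k+1}\gtrsim R_k$.
\begin{itemize}
\item[(i)] Cover $\mathcal N_{k+1}$ by cylinders $Q(z,R_{k+1})$ with $z\in\mathcal N_{k+1}$. Each $Q(z,2R_{k+1})$ lies in $\mathcal N_k$ and after the time $t_*-5R_{k+1}^2$, so $V^k$ and $V^{k+1}$ have no jumps there. Apply Lemma \ref{l.hit} with $(V,V')=(V^{k+1},V^k)$, $R=2R_{k+1}$ and $\eps=\eps_k$.
\item[(ii)] Cover $G_k\setminus G_{k+1}$ by cylinders $Q(z,R_{k+1}/2)$ with $z\in G_k\setminus G_{k+1}$. Each $Q(z,R_{k+1})$ lies in $\mathcal N_k$ and after the time $t_*$. Apply Lemma \ref{l.hit} with $(V,V')=(V^\infty,V^k)$, $R=R_{k+1}$ and $\eps=\eps_k$.
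\end{itemize}
In both cases $\Lambda$ can be taken independent of $k$. By \eqref{eq.order}, outside an event of probability at most $C(1+o_k/R_k)^dR_k^2/\eps_k$, the event $\mathcal A_k$ implies both $\mathcal A_{k+1}$ and the vanishing of $V^\infty$ near $G_k\setminus G_{k+1}$.

If none of these exceptional events occurs, then all $\mathcal A_k$ hold. Since $V^k=V^\infty$ for large $k$, the field $V^\infty$ then vanishes near the whole graph. Therefore
\begin{equation}\label{eq.pi}
\limsup_{n\to\infty}\pi_n(\omega)\le C\sum_{k\ge k_0}\Big(1+\frac{o_k}{R_k}\Big)^d\,\frac{R_k^2}{\eps_k},
\end{equation}
with $C$ independent of $N$, $i$, $k_0$ and $\omega$.\medskip

{\it Step 4: Averaging over the path.}
Until it leaves $B(x_0,\delta_0)$, the process $B$ is a Brownian motion with generator $\Delta$. For such a Brownian motion, scaling bounds the expectation of $(1+o_k/R_k)^d$ by a constant depending only on $d$. Since $\pi_n\le1$, Fatou's lemma and \eqref{eq.pi} give
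\[
\limsup_{n\to\infty}\mathbf E\,\pi_n(\omega)\le\mathbf P\Big(\sup_{t\le T}|B_t-x_0|\ge\delta_0\Big)+C\sum_{k\ge k_0}\frac{R_k^2}{\eps_k}.
\]
By \eqref{eq.sum}, the right-hand side tends to zero as $k_0\to\infty$. It does not depend on $N$ or $i$. Choosing $k_0$ large proves \eqref{eq.quarter}.
\end{proof}

We can now characterize the admissible moduli, without any regularity assumption on $\rho$.

\begin{thm}\label{t.iff}
Assume {\rm(H)}, and let $\rho:(0,1]\to(0,\infty)$ be nondecreasing. The following are equivalent.
\begin{itemize}
\item[(a)] The equation $du=\Delta u\,dt+g(u)\,dW$ is pathwise unique for every $g:\R\to\R$ such that $|g(s)-g(s')|^2\le\rho(|s-s'|)$ for $0<|s-s'|\le1$.
\item[(b)] The function $\rho$ satisfies \eqref{eq.yw}.
\end{itemize}
\end{thm}

\begin{proof}
Theorem \ref{t.unique} shows that (b) implies (a). Suppose that (b) fails. Put $p=2/(2-\alpha)$ and choose $0<\gamma_0<\frac12+\frac\alpha4<\gamma_1<1$, so that $2p\gamma_0<1+\alpha p<2p\gamma_1$. Let $H(s)=\max\{s^{\gamma_0},s^{\gamma_1}\}$ and
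\[
\sigma(s)=\inf_{0<t\le1}\rho(t)^{1/2}H(s/t).
\]
Then $\sigma^2\le\rho$ on $(0,1]$. Moreover, $\sigma(s)/s^{\gamma_0}$ is nondecreasing and $\sigma(s)/s^{\gamma_1}$ is nonincreasing. Splitting the infimum into dyadic ranges gives $\sigma(s)^{-2p}\lesssim\sum_{j\ge1}\rho(2^{-j})^{-p}H(2^js)^{-2p}$. Since $\int_0^\infty s^{\alpha p}H(s)^{-2p}\,ds<\infty$, we get
\[
\int_0^1\frac{s^{\alpha p}}{\sigma(s)^{2p}}\,ds\lesssim\sum_{j\ge1}\frac{2^{-j(1+\alpha p)}}{\rho(2^{-j})^p}\lesssim\int_0^1\frac{s^{\alpha p}}{\rho(s)^p}\,ds<\infty .
\]
In particular, $\sigma$ is positive on $(0,\infty)$. It thus satisfies (R), and Theorem \ref{t.non} applies. Finally, $\sigma$ is subadditive because $\sigma(s)/s$ is nonincreasing. So $g(s)=\sigma(|s|)$ has the modulus required in (a), and (a) fails.
\end{proof}

\section{Examples}\label{s.examples}

Assume (H) and consider equation \eqref{eq.she}. For $\sigma(s)=s^\gamma$ with $0<\gamma<1$, Theorems \ref{t.unique} and \ref{t.non} show that zero is the only solution if and only if
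\[
\gamma\ge\frac12+\frac\alpha4 .
\]
At the critical exponent, let $\sigma(s)=s^{\frac12+\frac\alpha4}\log^\beta(K+1/s)$, where $\beta\ge0$ and $K$ is large. Then $s\sigma'(s)/\sigma(s)$ stays in a compact subset of $(0,1)$, so $\sigma$ is subadditive and satisfies (R). Near zero, the integrand in \eqref{eq.yw} is comparable to $s^{-1}\log^{-4\beta/(2-\alpha)}(1/s)$. Hence zero is the only solution if and only if
\[
\beta\le\frac{2-\alpha}4 .
\]

Finally, consider the FitzHugh--Nagumo system studied in \cite{Ku}, now on a bounded interval with conormal boundary conditions and with independent space-time white noises:
\begin{align*}
du&=\big[(a_1u')'+u-u^3+v\big]\,dt+g_1(u)\,dW_1,\\
dv&=\big[(a_2v')'+au-bv\big]\,dt+g_2(v)\,dW_2 .
\end{align*}
Here $a,b>0$, and $a_1,a_2$ are measurable, bounded and bounded away from zero. Let $g_1,g_2$ have linear growth and, locally, a modulus of continuity of order $s^{3/4}\log^{1/4}(1/s)$. By Theorem \ref{t.ex}, the system has a unique global strong solution for all continuous initial data. If $g_1(0)=g_2(0)=0$, then Theorem \ref{t.pos} shows that it preserves nonnegativity.

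\end{document}
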